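\documentclass{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ad}{\operatorname{Ad}}

\title{The Liouville property and co-adapted couplings on solvable groups and coverings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine whether the Liouville property implies the Brownian coupling property. We first show that it does on homogeneous Riemannian manifolds. We then show that it does not on coverings of closed manifolds. For a solvable group of P.~Hall, every such covering and every centered, finitely supported, nondegenerate random walk is Liouville, and none of them can be coupled co-adaptively from all pairs of starting points.
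\end{abstract}

\maketitle

\section{Introduction}

This paper compares two ways in which Brownian motion on a Riemannian manifold may forget its starting point. The manifold is \emph{Liouville} if its bounded harmonic functions are constant. It has the \emph{Brownian coupling property} if, from any two points, one can run two Brownian motions with respect to a common filtration so that they meet almost surely. Such couplings are called \emph{co-adapted}, and they include the Markovian ones. The second property implies the first, and Kendall \cite{K1} established it under nonnegative Ricci curvature (see also \cite{Cr,LR}). We settle the converse question for homogeneous manifolds, for coverings of closed manifolds, and for random walks on groups.

If the couplings may anticipate the future, the converse is true in all these settings, apart from periodicity \cite{AT,CW,Gr}. It is well documented that co-adapted couplings can be slower than general ones \cite{BGM,BK1,BuK,Ku}, even exponentially so for certain finite chains \cite{KR}. Whether they exist at all is a separate problem. As Kendall points out in \cite{K2}, regularity theory does not provide them, and they have been constructed one family at a time \cite{BK2,BCK,K2}. To our knowledge, every obstruction previously found on a covering of a closed manifold or on a Cayley graph comes from a bounded harmonic function or from periodicity, and so rules out all couplings at once.

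One step of our coupling construction uses an idea of Baudoin and Cecil \cite{BC}. They realize the three dimensional solvable groups as groups of affine matrices, in which the diffusion takes the form, up to a drift,
\[
\Big(B_t,\ \int_0^t \exp(B_sA)\,\overline y\,dW_s\Big).
\]
Given the height $B$, the translation part is Gaussian, and its covariance is an exponential functional of $B$. We note two features of such functionals: they diverge when the height is centered, and they do not shrink when the height comes back down.

The first feature produces couplings. In Section \ref{s.2} we apply it along a chain of normal subgroups and prove that \emph{a homogeneous Riemannian manifold has the Brownian coupling property if and only if it is Liouville.}

The second feature resembles the mechanism of our obstruction. In Section \ref{s.3} we consider Hall's group \cite{Ha}
\[
\Gamma=\left\{\begin{pmatrix}1&a&c\\0&u&b\\0&0&1\end{pmatrix}\ \middle|\ u\in 2^{\Z},\ a,b,c\in\Z[\tfrac12]\right\},
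\]
a central extension of an arithmetic analogue of the group Sol, and we measure its elements by a $2$-adic length $\ell$. Centered random walks on $\Gamma$ are Liouville. Nevertheless, we prove in Section \ref{s.5} that any two such walks in a common filtration satisfy
\[
\PP\Big(\inf_n \ell\big(X_n'^{-1}X_n\big)\le \ell\big(X_0'^{-1}X_0\big)-m\Big)\le e^{2-\delta m},\qquad m\ge0,
\]
where $\delta>0$ does not depend on the coupling. Thus, \emph{whatever the generating set, there is no successful Markovian coupling from distant points such as $e$ and $\operatorname{diag}(1,2^n,1)$, $n$ large.} Allowing the coupling to see a bounded number of steps ahead does not help.

The argument uses only coarse properties of each process, which we isolate in Section \ref{s.4}. It therefore applies to Brownian motion as well: \emph{every Riemannian covering of a closed manifold with deck group $\Gamma$ is Liouville and fails to have the Brownian coupling property.} Some of these coverings are surfaces of constant curvature $-1$.

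\section{Couplings on Homogeneous Manifolds}\label{s.2}

In this section we fix our terminology and prove the affirmative result. The coupling is built on Lie groups in Section \ref{s.2.2} and transferred to homogeneous spaces in Section \ref{s.2.3}.

\subsection{Definitions}

Manifolds are connected and complete, and filtrations satisfy the usual conditions. Brownian motion has generator $\frac12\Delta$ and transition density $p_t$.

\begin{definition}
An adapted process $B$ is an $(\F_t)$-Brownian motion if, for every $s$, the conditional law of $(B_{s+t})_{t\ge0}$ given $\F_s$ is that of Brownian motion started at $B_s$. A \emph{co-adapted coupling} is a pair of $(\F_t)$-Brownian motions for one filtration. It is \emph{successful} if the two processes almost surely meet at a finite time.
\end{definition}

Optional stopping shows that a bounded harmonic function takes the same value at the two starting points of a successful coupling. In the other direction, Cranston and Wang \cite{CW} proved that a Liouville manifold with Ricci curvature bounded below satisfies
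\begin{equation}\label{e.tv}
\lim_{t\to\infty}\|p_t(x,\cdot)-p_t(y,\cdot)\|_{L^1}=0\qquad\text{for all }x,y.
\end{equation}
This is equivalent to the existence of successful couplings when no adaptedness is required.

\subsection{A Probabilistic Representation of the Difference}\label{s.2.2}

Recall that a connected Lie group is amenable exactly when its quotient by the radical is compact.

\begin{proposition}\label{p.lie}
Let $G$ be a connected amenable Lie group whose Lie algebra $\mathfrak g$ carries an inner product. For any two starting points there are $(\F_t)$-Brownian motions $W,W'$ in $\mathfrak g$ such that the solutions of
\[
d\xi=\xi\circ dW,\qquad d\xi'=\xi'\circ dW'
\]
meet almost surely.
\end{proposition}

\begin{proof}
The universal cover of $G$ is also amenable, so we may assume that $G$ is simply connected. It is then the semidirect product of its radical and a compact group $K$. We argue by induction on the dimension of the radical $\mathfrak r$.

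If $\mathfrak r=0$, then $G$ is compact and $\xi$ is the Riemannian Brownian motion. On a compact manifold the mirror coupling of \cite{Cr,K1} is successful, because the distance is bounded and is dominated by a one dimensional Brownian motion with bounded drift.

If $\mathfrak r\ne0$, choose a minimal nonzero abelian ideal $\mathfrak v$. Then $V=\exp\mathfrak v$ is a closed normal vector subgroup, and $G$ acts irreducibly on $\mathfrak v$. By Lie's theorem $[\mathfrak g,\mathfrak r]$ acts trivially in an irreducible representation. The radical therefore acts through the commutant, which is $\mathbb R$, $\mathbb C$ or the quaternions by Schur's lemma. Since $K$ is compact, it follows that
\begin{equation}\label{e.sim}
\Ad(g)|_{\mathfrak v}=\chi(g)O(g),
\end{equation}
where $\chi:G\to(0,\infty)$ is a homomorphism and $O(g)$ stays in a compact subset of $GL(\mathfrak v)$.

Split $W=W^{\mathfrak v}+W^\perp$ orthogonally, and identify $\mathfrak v^\perp$ with $\mathfrak g/\mathfrak v$. The image of $\xi$ in $G/V$ solves the equation of the same type driven by $W^\perp$. By induction we can choose $W^\perp,W'^\perp$ so that the images of $\xi$ and $\xi'$ meet at a finite stopping time $\sigma$. Let $W^{\mathfrak v}$ be independent of this construction, and put $W'^{\mathfrak v}=W^{\mathfrak v}$ up to time $\sigma$.

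After $\sigma$ we take $dW'^\perp=dW^\perp$. Then $\xi'_t=\exp(v_t)\xi_t$ with $v_t\in\mathfrak v$, and
\[
dv_t=\Ad(\xi_t)\big(dW'^{\mathfrak v}_t-dW_t^{\mathfrak v}\big).
\]
There is no It\^o correction, since $\Ad(\xi_t)|_{\mathfrak v}$ depends only on the image of $\xi_t$ in $G/V$. If $v_\sigma=0$ we are done. Otherwise let $e_t$ be the unit vector in the direction of $\Ad(\xi_t)^{-1}v_\sigma$, and set
\[
dW'^{\mathfrak v}_t=dW_t^{\mathfrak v}-2e_t\langle e_t,dW^{\mathfrak v}_t\rangle .
\]
By L\'evy's characterization $W'$ is a Brownian motion, and
\[
v_t=\Big(1-2\int_\sigma^t\frac{\langle e_s,dW^{\mathfrak v}_s\rangle}{|\Ad(\xi_s)^{-1}v_\sigma|}\Big)v_\sigma .
\]

We now condition on $\F_\sigma$ and on the whole path of $W^\perp$, as in \cite[Section 4.1]{BC}. The integral becomes a Gaussian process with independent increments. By (\ref{e.sim}) its variance is at least a positive multiple of $\int_\sigma^t\chi(\xi_s)^2\,ds$. The process $\log\chi(\xi_s)$ is an affine function of $W_s$, so it is constant or a driftless Brownian motion. Hence the variance tends to infinity almost surely, and $v_t$ reaches $0$.
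\end{proof}

\subsection{Classification}\label{s.2.3}

\begin{theorem}\label{t.hom}
Let $M$ be a homogeneous Riemannian manifold and $G$ the identity component of its isometry group. The following are equivalent:
\begin{enumerate}
\item $M$ has the Brownian coupling property;
\item $M$ is Liouville;
\item $G$ is amenable and unimodular.
\end{enumerate}
\end{theorem}

\begin{proof}
We have already seen that (1) implies (2).

Assume (3), and write $M=G/K$ with $K$ compact. Give $G$ a left-invariant, right $K$-invariant metric for which $G\to M$ is a Riemannian submersion. Its fibers are totally geodesic, so Brownian motions on $G$ project to Brownian motions on $M$ in the same filtration. Since $G$ is unimodular, its Brownian motion solves $d\xi=\xi\circ dW$. Proposition \ref{p.lie} gives (1).

That (2) implies (3) is not new. We recall the entropy argument, in the manner of \cite{Ka}. By the Gaussian bounds of \cite{LY}, the entropy $H(t)=-\int p_t(x,w)\log p_t(x,w)\,dw$ is finite. It does not depend on $x$, so
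\[
H(t+1)-H(t)=\int p_1(x,y)\int p_t(y,w)\log\frac{p_t(y,w)}{p_{t+1}(x,w)}\,dw\,dy .
\]
For $t\ge1$ the Harnack inequality of \cite{LY} bounds the ratio by $\Lambda=e^{C(1+d(x,y)^2)}$. The inner integral is nonnegative, at most $\log\Lambda$, and at most $\Lambda\|p_t(y,\cdot)-p_{t+1}(x,\cdot)\|_{L^1}$. By (\ref{e.tv}) and dominated convergence, $H(n)=o(n)$. Jensen's inequality gives $H(n)\ge-\log p_{2n}(x,x)$, so the bottom of the spectrum of $M$ is zero. If $G$ were nonamenable or nonunimodular, $M$ would have positive Cheeger constant \cite{Pi}, and hence a spectral gap.
\end{proof}

\begin{example}
Every left-invariant Riemannian metric on a nilpotent Lie group, or on Sol, has the Brownian coupling property. Outside the abelian case these metrics have directions of negative Ricci curvature, so the theorem of \cite{K1} does not apply to them.
\end{example}

\section{Hall's Group and its Representations}\label{s.3}

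This section contains the algebra behind the negative results. We attach two affine representations to $\Gamma$, and show that they govern the length of $\beta^{-1}g\alpha$ when $g$ is long and $\alpha,\beta$ are short.

From now on $|\cdot|$ applied to a matrix entry is the $2$-adic absolute value, with $|2|=\frac12$, and $\log$ is taken in base $2$. For a rational matrix or vector, $\|\cdot\|$ is the largest absolute value of an entry. Thus
\[
\|P+P'\|\le\max(\|P\|,\|P'\|),\qquad \|PP'\|\le\|P\|\,\|P'\|,
\]
with equality in the first relation when $\|P\|\neq\|P'\|$, and in the second when $P$ is a column and $P'$ is a row. We write $E_{ij}$ for the matrix units.

The elements of $\Gamma$ and their inverses are
\[
g=\begin{pmatrix}1&a&c\\0&u&b\\0&0&1\end{pmatrix},\qquad
g^{-1}=\begin{pmatrix}1&-a/u&\tilde c\\0&1/u&-b/u\\0&0&1\end{pmatrix},\qquad \tilde c=\frac{ab}{u}-c .
\]
The group is generated by $\mathbf t=\operatorname{diag}(1,2,1)$, $\mathbf x=I+E_{12}$ and $\mathbf y=I+E_{23}$. Define the \emph{height} and the \emph{length} by
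\[
h(g)=\log|u|,\qquad \ell(g)=\log\max(\|g\|,\|g^{-1}\|).
\]
The height is a homomorphism onto $\Z$, and its kernel $\Gamma_0$ is nilpotent. The length takes nonnegative integer values and satisfies
\[
\ell(g^{-1})=\ell(g),\qquad \ell(gg')\le\ell(g)+\ell(g'),\qquad -\ell(g)\le h(g)\le\ell(g).
\]
For example, $\ell(\mathbf t^n)=n$ for $n\ge0$.

\subsection{Affine Representations}

The maps
\[
A_+(g)=\begin{pmatrix}u&b\\0&1\end{pmatrix},\qquad A_-(g)=\begin{pmatrix}1/u&-a/u\\0&1\end{pmatrix}
\]
are homomorphisms, and $\|A_\pm(g)\|\le2^{\ell(g)}$. Together they give a faithful representation of the quotient of $\Gamma$ by its center. It corresponds to the representation in \cite[Section 3]{BC} with two real eigenvalues of opposite signs. Along a walk $X_n=s_1\cdots s_n$, the translation part of $A_+(X_n)$ is $\sum_{j\le n}u(X_{j-1})b(s_j)$, the discrete form of the stochastic integral in the introduction.

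For a nonzero row $q=(q_1,q_2)\in\mathbb Q^2$ we define its \emph{depth}
\[
\rho(q)=\log\|q\|-\log|q_1|\in[0,\infty].
\]
If $q_1=0$, then $qA_\pm(g)=q$. If $q_1\ne0$, the first coordinate of $qA_\pm(g)$ is $q_1u^{\pm1}$, and therefore
\begin{equation}\label{e.depth}
\log\|qA_\pm(g)\|-\log\|q\|=\rho(qA_\pm(g))-\rho(q)\pm h(g).
\end{equation}

\begin{proposition}\label{p.depth}
Let $r$ and $n$ be positive integers, let $\ell(s)\le r$, and let $z_n\in\Gamma$ have entries $u=1$, $a=b=2^{-n}$, $c=0$.
\begin{enumerate}
\item If $\rho(q)<\infty$, then $\rho(qA_\pm(s))$ differs from $\rho(q)$ by at most $2r$.
\item If $\rho(q)>r$, then $\|qA_\pm(s)\|=\|q\|$.
\item If $\rho(q)<n$, then $\rho(qA_\pm(z_n))=n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Both $A_\pm(s)$ and its inverse have norm at most $2^r$, so (1) follows from (\ref{e.depth}). In (2) we have $|q_2|>2^r|q_1|$, and $qA_\pm(s)$ differs from $(0,q_2)$ by a vector of norm at most $2^r|q_1|$. In (3) we have $qA_\pm(z_n)=(q_1,q_2\pm2^{-n}q_1)$ and $|q_2|<2^n|q_1|=|2^{-n}q_1|$.
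\end{proof}

\subsection{A Rank One Approximation}

The next proposition bounds the effect of a left and a right multiplication by a product of two separate factors. This is the reason why correlating the two walks will be of no use.

\begin{proposition}\label{p.rank}
Let $D\ge1$, and let $g\in\Gamma$ satisfy $\ell(g)>8D$ and $\|g\|\ge\|g^{-1}\|$. There are nonzero rows $q,q'\in\mathbb Q^2$ and a number $\kappa\ge0$ such that
\[
\max(\|q\|\,\|q'\|,\kappa)=2^{\ell(g)}
\]
and, for all $\alpha,\beta\in\Gamma$ of length at most $D$,
\begin{equation}\label{e.rank}
2^{\ell(\beta^{-1}g\alpha)}\ge\max\big(\|qA_+(\alpha)\|\,\|q'A_-(\beta)\|,\ \kappa\big).
\end{equation}
\end{proposition}

\begin{proof}
Put $N=\|g\|=2^{\ell(g)}$, $w=\beta^{-1}g\alpha$ and $\Lambda=2^{\ell(w)}$. Since $N>2^{8D}$,
\begin{equation}\label{e.err}
\Lambda\ge2^{-2D}N>2^{2D}N^{1/2}.
\end{equation}
Let $Q$ be the upper right $2\times2$ block of $g$, and $L$ the upper left block of $\beta^{-1}$:
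\[
Q=\begin{pmatrix}a&c\\u&b\end{pmatrix},\qquad L=\begin{pmatrix}1&-a(\beta)/u(\beta)\\0&1/u(\beta)\end{pmatrix}.
\]
Then $\|Q\|=N$ and $\det Q=u\tilde c$. Outside this block, $g$ coincides with $E_{11}+E_{33}$. Hence the upper right block of $w$ equals $LQA_+(\alpha)$ plus a block of $\beta^{-1}(E_{11}+E_{33})\alpha$. The latter has norm at most $2^{2D}$, so
\begin{equation}\label{e.block}
\|LQA_+(\alpha)\|\le\Lambda .
\end{equation}

We will find a matrix $Q_0$ of rank one and a number $\kappa$, both depending only on $g$, such that
\begin{equation}\label{e.goal}
\max(\|Q_0\|,\kappa)=N,\qquad \|LQ_0A_+(\alpha)\|\le\Lambda,\qquad\kappa\le\Lambda .
\end{equation}
This suffices. Indeed, write $Q_0$ as the product of the column $(q_2',q_1')^T$ and the row $q$. The column $L(q_2',q_1')^T$ has the same entries as the row $q'A_-(\beta)$, in the opposite order. Therefore $\|Q_0\|=\|q\|\,\|q'\|$ and $\|LQ_0A_+(\alpha)\|=\|qA_+(\alpha)\|\,\|q'A_-(\beta)\|$.

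Suppose first that $|u|\le N^{1/2}$. Since $|\tilde c|\le\|g^{-1}\|\le N$, we have $|\det Q|\le N^{3/2}$. Pick an entry of $Q$ of absolute value $N$, and change the diagonally opposite entry so that the determinant vanishes. The resulting matrix $Q_0$ satisfies $\|Q_0\|=N$ and $\|Q-Q_0\|\le N^{1/2}$. By (\ref{e.err}) and (\ref{e.block}), the relations (\ref{e.goal}) hold with $\kappa=0$.

Suppose next that $|u|>N^{1/2}$. Take $Q_0=Q+\tilde cE_{12}$, which has rank one, and $\kappa=|\tilde c|\le N$. Then $\max(\|Q_0\|,\kappa)=\max(\|Q\|,\kappa)=N$. Every entry of $g^{-1}$ other than $\tilde c$ has absolute value at most $N^{1/2}$. Moreover $\alpha^{-1}E_{13}\beta=E_{13}$, so
\[
\|w^{-1}-\tilde cE_{13}\|\le2^{2D}N^{1/2}.
\]
With (\ref{e.err}) this gives $\kappa\le\Lambda$. Finally,
\[
LQ_0A_+(\alpha)=LQA_+(\alpha)+\tilde cE_{12},
\]
which has norm at most $\Lambda$ by (\ref{e.block}).
\end{proof}

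\section{Random Walks and Brownian Motion}\label{s.4}

We now describe the processes to which our estimate applies, and check that they are Liouville. Time runs through $\mathbb N$ or $[0,\infty)$. A statement involving a stopping time $\sigma$ is understood on the event $\{\sigma<\infty\}$.

\subsection{Admissible Processes}

Fix a finite symmetric set $S\subset\Gamma$ containing $e$, and an integer $r\ge1$ such that $\ell\le r$ on $S$.

\begin{definition}
An adapted $\Gamma$-valued process $\gamma$ is \emph{admissible} if the following hold.
\begin{enumerate}
\item[(A1)] It is right-continuous, with finitely many jumps in each bounded time interval, and every jump $\gamma_{t-}^{-1}\gamma_t$ lies in $S$.
\item[(A2)] For all stopping times $\sigma\le\tau$ with $\tau-\sigma$ bounded,
\[
-r\le\E\big[h(\gamma_\tau)-h(\gamma_\sigma)\mid\F_\sigma\big]\le r .
\]
\item[(A3)] For each $z\in\Gamma$ there are an integer $T\ge1$ and $\epsilon>0$ such that, for every stopping time $\sigma$,
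\[
\PP\big(\gamma_\sigma^{-1}\gamma_{\sigma+T}\in SzS\mid\F_\sigma\big)\ge\epsilon .
\]
\item[(A4)] For each $T$ there is $D_0\ge0$ such that, for every stopping time $\sigma$,
\[
\PP\Big(\sup_{t\le T}\ell(\gamma_\sigma^{-1}\gamma_{\sigma+t})>D_0\ \Big|\ \F_\sigma\Big)\le\tfrac18 .
\]
\end{enumerate}
We refer to $S$, $r$ and the constants in (A3) and (A4) as the \emph{data}.
\end{definition}

\begin{example}[Random walks]\label{x.walk}
Let $\mu$ be a finitely supported probability measure on $\Gamma$. Assume that it is \emph{nondegenerate}, meaning that its support generates $\Gamma$ as a semigroup, and \emph{centered}, meaning that $\sum_sh(s)\mu(s)=0$. Simple random walk on any Cayley graph of $\Gamma$, lazy or not, is an instance.

Let $X_n=X_0s_1\cdots s_n$ be a $\mu$-walk adapted to $(\F_n)$. We say that it has \emph{look-ahead $k$} if, for each $n$, the sequence $(s_j)_{j>n+k}$ is independent of $\F_n$. Two walks with look-ahead $0$ in one filtration form a co-adapted coupling. Couplings that look ahead have been used to beat Markovian ones, for instance in \cite{HV}.

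Such a walk is admissible, with data depending only on $\mu$ and $k$. Let $S$ contain all products of at most $k+1$ elements of the support. Then (A1) holds, and (A4) holds because the steps are bounded. The process $\E[h(X_{n+k})\mid\F_n]$ is a martingale at bounded distance from $h(X_n)$, which gives (A2) for large $r$. For (A3), write $z$ as a product of $j$ elements of the support, take $T=k+j$, and prescribe the last $j$ steps.
\end{example}

\begin{example}[Coverings]\label{x.cover}
Let $M$ be a regular Riemannian covering of a closed manifold, with deck group $\Gamma$. Fix $o\in M$, and $R$ such that every point is within distance $R$ of the orbit $\Gamma o$. Let $S=\{s\mid d(o,so)\le2R+3\}$. Cutting a geodesic into pieces of length at most $1$ shows that
\begin{equation}\label{e.chain}
\ell(\gamma'^{-1}\gamma)\le r\,(d(x,x')+1)\quad\text{if}\quad d(x,\gamma o)\le R+1,\ \ d(x',\gamma'o)\le R+1 .
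\end{equation}

Let $B$ be an $(\F_t)$-Brownian motion started at $\gamma_0o$. Keep $\gamma_t$ constant until $d(B_t,\gamma_to)$ reaches $R+1$. At that moment replace it by the first element, in a fixed enumeration of $\Gamma$, whose orbit point is within distance $R$ of $B_t$, and continue in the same way. We claim that $\gamma$ is admissible, with data depending only on $M$ and $o$.

Property (A1) follows from the continuity of $B$. By Hodge theory on $M/\Gamma$, there is a harmonic function $f$ on $M$ with $f(gx)=f(x)+h(g)$. Its gradient is bounded, so $f(B_t)$ is a martingale. Since $f(B_t)-h(\gamma_t)=f(\gamma_t^{-1}B_t)$ is bounded, (A2) holds for large $r$.

Given $\F_\sigma$, the process $\gamma_\sigma^{-1}B_{\sigma+t}$ is a Brownian motion started in the compact ball $\overline B(o,R+1)$. At time $1$ it lies in $B(zo,1)$ with probability bounded below, and in that case $\gamma_\sigma^{-1}\gamma_{\sigma+1}\in zS$. This is (A3). The Ricci curvature is bounded below, so up to time $T$ this motion stays in a fixed large ball with probability at least $\frac78$. Together with (\ref{e.chain}), this gives (A4).
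\end{example}

\subsection{The Liouville Property}

The following is a direct consequence of classical theorems.

\begin{proposition}\label{p.liou}
The measures $\mu$ of Example \ref{x.walk} and the manifolds $M$ of Example \ref{x.cover} admit no nonconstant bounded harmonic functions.
\end{proposition}

\begin{proof}
The height of the $\mu$-walk is an irreducible recurrent walk on $\Z$, so the $\mu$-walk returns to $\Gamma_0$ from every starting point. The restriction to $\Gamma_0$ of a bounded harmonic function is harmonic for the law of the first return, which is nondegenerate on $\Gamma_0$. On a countable nilpotent group, the bounded harmonic functions of any nondegenerate probability measure are constant (\cite{DM}; see also \cite{FHTV}). Optional stopping then shows that the function is constant on $\Gamma$.

The manifold $M/\Gamma_0$ is a $\Z$-covering of a closed manifold, and is therefore recurrent. Lyons and Sullivan \cite{LS} proved that a nilpotent covering of a recurrent manifold is Liouville.
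\end{proof}

In particular (\ref{e.tv}) holds on $M$, so successful couplings exist if they are allowed to anticipate.

\section{Lower bounds for the distance}\label{s.5}

We first estimate the motion of a row vector under one admissible process. We then combine two such estimates by means of Proposition \ref{p.rank}, and deduce the negative results.

\subsection{Preliminaries}

The next proposition says that the norm of a row vector cannot decrease much on average, and increases if its depth is small. Related phenomena for a single centered walk on an affine group were studied in \cite{BBE,CKW}. We need a form that holds at the stopping times of a larger filtration.

\begin{proposition}\label{p.one}
Let $\gamma$ be admissible and let $\sigma\le\tau$ be stopping times with $\tau-\sigma$ bounded. Let a nonzero row $q$ and a sign be given, both $\F_\sigma$-measurable, and put $q_t=qA_\pm(\gamma_\sigma^{-1}\gamma_t)$ for $t\ge\sigma$.
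\begin{enumerate}
\item We have $\E[\log\|q_\tau\|-\log\|q\|\mid\F_\sigma]\ge-2r$.
\item If $\rho(q)\le r$, then $\E[\log\|q_\tau\|-\log\|q\|\mid\F_\sigma]\ge\E[\rho(q_\tau)\mid\F_\sigma]-2r$.
\item There is an integer $T\ge1$, depending only on the data, such that
\[
\PP\big(\rho(q_t)\ge10r\text{ for some }t\in[\sigma,\sigma+T]\mid\F_\sigma\big)\ge\tfrac34 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Part (2) follows at once from (\ref{e.depth}) and (A2).

For (1), let $\nu$ be the first time $t\ge\sigma$ at which $\rho(q_t)\le r$. By Proposition \ref{p.depth}(2), the norm $\|q_t\|$ is constant up to and including time $\nu$. On $\{\nu\le\tau\}$ we apply (\ref{e.depth}) between the times $\nu$ and $\tau$, and use $\rho(q_\tau)\ge0$. In all cases we obtain
\[
\log\|q_\tau\|-\log\|q\|\ge-r\pm\big(h(\gamma_\tau)-h(\gamma_{\tau\wedge\nu})\big),
\]
and (A2) gives the claim.

For (3), let $T_0$ and $\epsilon$ be given by (A3) for $z=z_{12r}$. Suppose that a row has depth less than $10r$, and apply to it $A_\pm(szs')$ with $s,s'\in S$. By Proposition \ref{p.depth}, its depth is less than $12r$ after the first factor, equal to $12r$ after the second, and at least $10r$ after the third. So the conditional probability that $\rho(q_t)<10r$ throughout $[\sigma,\sigma+jT_0]$ is at most $(1-\epsilon)^j$. Take $T=jT_0$ with $j$ large.
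\end{proof}

\subsection{The Main Inequality}

Let $\gamma$ and $\gamma'$ be admissible for the same filtration and with the same data. Nothing else is assumed about their joint law. We write
\[
g_t=\gamma_t'^{-1}\gamma_t,\qquad \ell_t=\ell(g_t).
\]
Call $g\in\Gamma$ \emph{stable} if $\ell(s'^{-1}gs)\ge\ell(g)$ for all $s,s'\in S$, and \emph{unstable} otherwise. A jump out of a stable element cannot decrease $\ell_t$. From an unstable element, we show that $\ell_t$ increases on average.

\begin{proposition}\label{p.cycle}
There is a constant $D\ge r$, depending only on the data, with the following property. Let $\sigma$ be a stopping time. On the event that $g_\sigma$ is unstable and $\ell_\sigma>8D$, there is a finite stopping time $\tau>\sigma$ such that
\[
-2D\le\ell_t-\ell_\sigma\le2D\quad\text{for }\sigma\le t\le\tau,\qquad \E[\ell_\tau-\ell_\sigma\mid\F_\sigma]\ge1 .
\]
Moreover, either $\tau\ge\sigma+1$ or one of the two processes jumps at time $\tau$.
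\end{proposition}

\begin{proof}
Take $T$ from Proposition \ref{p.one}(3), then $D_0$ from (A4), and put $D=D_0+r$. Exchanging $\gamma$ and $\gamma'$ replaces $g_t$ by its inverse, which affects neither its length nor its stability. After splitting according to an event of $\F_\sigma$, we may thus assume that $\|g_\sigma\|\ge\|g_\sigma^{-1}\|$. Let $q,q',\kappa$ be given by Proposition \ref{p.rank} for $g_\sigma$. They are $\F_\sigma$-measurable, being functions of $g_\sigma$.

Choose $s,s'\in S$ with $\ell(s'^{-1}g_\sigma s)<\ell_\sigma$. By (\ref{e.rank}) we have $\kappa<2^{\ell_\sigma}$. It follows that
\[
\|q\|\,\|q'\|=2^{\ell_\sigma}\qquad\text{and}\qquad\|qA_+(s)\|\,\|q'A_-(s')\|<\|q\|\,\|q'\| .
\]
By Proposition \ref{p.depth}(2), one of $q,q'$ has depth at most $r$. We treat the case $\rho(q)\le r$; the other is identical, since Proposition \ref{p.one} holds for both signs.

For $t\ge\sigma$ put
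\[
\alpha_t=\gamma_\sigma^{-1}\gamma_t,\quad\beta_t=\gamma_\sigma'^{-1}\gamma'_t,\quad q_t=qA_+(\alpha_t),\quad q'_t=q'A_-(\beta_t),
\]
so that $g_t=\beta_t^{-1}g_\sigma\alpha_t$. Let $\tau$ be the first time $t\ge\sigma$ at which
\[
t=\sigma+T,\qquad\text{or}\quad\rho(q_t)\ge10r,\qquad\text{or}\quad\max(\ell(\alpha_t),\ell(\beta_t))>D_0 .
\]
None of these holds at time $\sigma$, and the last two can first occur only at a jump. On $[\sigma,\tau]$ both $\alpha_t$ and $\beta_t$ have length at most $D$, which gives the bound on $\ell_t-\ell_\sigma$. It also allows us to use (\ref{e.rank}):
\begin{equation}\label{e.split}
\ell_\tau-\ell_\sigma\ge\big(\log\|q_\tau\|-\log\|q\|\big)+\big(\log\|q'_\tau\|-\log\|q'\|\big).
\end{equation}

By Proposition \ref{p.one}(3) and (A4), with conditional probability at least $\frac34-\frac18-\frac18=\frac12$, the depth of $q_t$ reaches $10r$ during $[\sigma,\sigma+T]$ while $\ell(\alpha_t)$ and $\ell(\beta_t)$ remain at most $D_0$. Therefore $\E[\rho(q_\tau)\mid\F_\sigma]\ge5r$. Applying Proposition \ref{p.one}(2) to the first term of (\ref{e.split}) and Proposition \ref{p.one}(1) to the second, we find
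\[
\E[\ell_\tau-\ell_\sigma\mid\F_\sigma]\ge(5r-2r)-2r=r\ge1 .\qedhere
\]
\end{proof}

\begin{theorem}\label{t.main}
Let $\gamma,\gamma'$ be admissible for the same filtration and with the same data, and let their starting points be deterministic. There is $\delta>0$, depending only on the data, such that for every $m\ge0$,
\[
\PP\Big(\inf_t\ell_t\le\ell_0-m\Big)\le e^{2-\delta m}.
\]
\end{theorem}

\begin{proof}
We may assume that $m\le\ell_0$. Take $D$ from Proposition \ref{p.cycle}, and set
\[
\delta=\frac1{4D^2},\qquad\lambda=\max(8D,\ \ell_0-m+2D).
\]
Since $e^{-x}\le1-x+x^2$ for $-1\le x\le1$, the stopping times of Proposition \ref{p.cycle} satisfy
\begin{equation}\label{e.super}
\E\big[e^{-\delta(\ell_\tau-\ell_\sigma)}\mid\F_\sigma\big]\le1-\delta+4D^2\delta^2=1 .
\end{equation}

Define stopping times recursively, starting from $\tau_0=0$. If $\tau_n=\infty$ or $\ell_{\tau_n}\le\lambda$, put $\tau_{n+1}=\tau_n$. Otherwise let $\sigma_n$ be the first time $t\ge\tau_n$ at which $g_t$ is unstable. The length is nondecreasing from time $\tau_n$ up to and including time $\sigma_n$. If $\sigma_n=\infty$, put $\tau_{n+1}=\infty$. If $\sigma_n<\infty$, then $\ell_{\sigma_n}>\lambda\ge8D$, and we let $\tau_{n+1}$ be the time associated with $\sigma_n$ by Proposition \ref{p.cycle}.

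Put $Z_n=e^{-\delta\ell_{\tau_n}}$ if $\tau_n<\infty$, and $Z_n=0$ otherwise. By (\ref{e.super}) and the monotonicity just noted, $(Z_n)$ is a nonnegative supermartingale for $(\F_{\tau_n})$. Let $\Omega_0$ be the event that $\tau_n<\infty$ and $\ell_{\tau_n}\le\lambda$ for some $n$. The maximal inequality and the bound $\lambda\le\ell_0-m+8D$ give
\[
\PP(\Omega_0)\le e^{-\delta(\ell_0-\lambda)}\le e^{8\delta D-\delta m}\le e^{2-\delta m}.
\]

Outside $\Omega_0$, each finite interval $(\tau_n,\tau_{n+1}]$ has length at least $1$ or contains a jump. Hence $\tau_n\to\infty$ by (A1). On $[\tau_n,\tau_{n+1})$ we have
\[
\ell_t\ge\ell_{\tau_n}-2D>\lambda-2D\ge\ell_0-m .
\]
As $\ell_t$ is an integer, its infimum is attained, and so exceeds $\ell_0-m$.
\end{proof}

\subsection{Nonexistence of Successful Couplings}

It remains to apply Theorem \ref{t.main} to the examples of Section \ref{s.4}. Recall that $\ell$ is unbounded on $\Gamma$.

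\begin{theorem}\label{t.walk}
Let $\mu$ be a centered, nondegenerate, finitely supported probability measure on $\Gamma$. All bounded $\mu$-harmonic functions are constant. However, for each $k\ge0$ there is $\delta>0$ such that any two $\mu$-walks with look-ahead $k$ in a common filtration, started at $g$ and $e$, satisfy
\[
\PP\big(X_n=X'_n\text{ for some }n\big)\le e^{2-\delta\ell(g)}.
\]
In particular, no Cayley graph of $\Gamma$ admits successful Markovian couplings from all pairs of starting points.
\end{theorem}

\begin{proof}
The first assertion is Proposition \ref{p.liou}. If the walks meet, then $\inf_n\ell_n=0$. Apply Example \ref{x.walk} and Theorem \ref{t.main} with $m=\ell(g)$.
\end{proof}

\begin{theorem}\label{t.cover}
Let $M$ be a regular Riemannian covering of a closed manifold with deck group $\Gamma$, and let $o\in M$. Then $M$ is Liouville. However, there are $c,C>0$ such that every co-adapted coupling of Brownian motions started at $go$ and $o$ satisfies
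\[
\PP\Big(\inf_{t\ge0}d(B_t,B'_t)\le c\,\ell(g)\Big)\le Ce^{-c\,\ell(g)}.
\]
In particular, $M$ does not have the Brownian coupling property.
\end{theorem}

\begin{proof}
The Liouville property is again Proposition \ref{p.liou}. Let $\gamma,\gamma'$ be the processes attached to $B,B'$ in Example \ref{x.cover}, with $\gamma_0=g$ and $\gamma'_0=e$. Suppose that $\ell(g)\ge4r$ and $\inf_td(B_t,B'_t)\le\ell(g)/(4r)$. Then (\ref{e.chain}) gives $\inf_t\ell_t\le\ell(g)/2$, which has probability at most $e^{2-\delta\ell(g)/2}$ by Theorem \ref{t.main}. The values $\ell(g)<4r$ are absorbed in $C$.
\end{proof}

\begin{example}[A hyperbolic surface]
The fundamental group of a closed orientable surface of genus $3$ maps onto the free group of rank $3$, and hence onto $\Gamma$. The corresponding covering of a hyperbolic metric is a Liouville surface of curvature $-1$ without the Brownian coupling property. The same is true, apart from the curvature, for every other metric on the closed surface.
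\end{example}

\begin{example}[The quotient by the center]
The obstruction disappears modulo the center. On the quotient group, consider the uniform measure on $\{e,\mathbf t^{\pm1},\mathbf x^{\pm1},\mathbf y^{\pm1}\}$. To \emph{perturb by $s$} will mean that the second walk takes the step $s$ when the first takes $e$, takes $e$ when the first takes $s$, and otherwise copies the first.

Perturb by $\mathbf t$ until the heights agree. Then $X'X^{-1}$ lies in the abelian group $\Z[\frac12]^2$ with coordinates $(a,b)$, and equal steps leave it unchanged. Choose $j$ with $a\in2^{-j}\Z$, and perturb by $\mathbf x$ only at the times when $u(X)=2^j$. There are infinitely many such times, and along them $a$ performs a lazy simple random walk on $2^{-j}\Z$, so it reaches $0$. The coordinate $b$ is then treated in the same way with $\mathbf y$. Thus the existence of successful co-adapted couplings can be lost in a central extension.
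\end{example}

\begin{remark}
The absolute value must be ultrametric for the argument of this section: in the real Lie group of the same matrices, small changes of the corner entry add up, and Proposition \ref{p.lie} provides a successful coupling. Our examples do not decide whether the Liouville property implies the Brownian coupling property for \emph{universal} coverings of closed manifolds, and we leave this question open.
\end{remark}

\end{document}
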